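\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbb E}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}

\title{A Variational Principle for Random Matchings in the Plane\\
and Talagrand's Ultimate Matching Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the asymptotic cost of optimally matching uniform random points in a square, for every coercive convex cost of polynomial growth. The limit is the value of a variational problem for planar martingales. In particular, the constant in the Ajtai--Koml\'os--Tusn\'ady theorem exists for every exponent $p\ge1$. From the dual problem we deduce that Talagrand's ultimate matching conjecture is false: it fails at the endpoint $(2,\infty)$, and no universal constant works for the finite exponents.
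\end{abstract}

\section{Introduction}

\subsection{Statement of results}

Let $X_1,\dots,X_N,Y_1,\dots,Y_N$ be independent uniform points of $\Omega=[0,1]^2$, and for $p\ge1$ let
$$C_p(N)=\min_{\pi}\frac1N\sum_{i=1}^N|X_i-Y_{\pi(i)}|^p,$$
where $\pi$ runs over all permutations. A classical theorem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT} says that $\E C_p(N)$ is of order $(\log N/N)^{p/2}$. It leaves the following question, which Talagrand \cite{Tal} asks for $p=1$.

\medskip
\noindent{\bf Problem 1 (The matching constant)} {\it Does $(N/\log N)^{p/2}\,\E C_p(N)$ converge, and to what?}
\medskip

For $p=2$, Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} predicted the limit $1/2\pi$ by linearizing the Monge--Amp\`ere equation. Ambrosio, Stra and Trevisan \cite{AST} proved this, and \cite{AGT} extends it to other domains and densities. In dimension at least three the corresponding limit exists for all $p$, by Goldman and Trevisan \cite{GT}. The planar results known to us are confined to the quadratic cost.

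We treat general convex costs, and two models at once. Let $\mu$ be the empirical measure of the $X_i$. Let $\mu'$ be either Lebesgue measure on $\Omega$, in which case we put $\sigma=1$, or the empirical measure of the $Y_i$, in which case we put $\sigma=2$. Define
$$r=\Big(\frac{\sigma\log N}{8\pi N}\Big)^{1/2},\qquad T_N(c)=\inf_\gamma\int c\Big(\frac{y-x}{r}\Big)\,d\gamma(x,y),$$
where $\gamma$ runs over the couplings of $\mu$ and $\mu'$.

Let $B$ be a standard planar Brownian motion with its natural filtration. Let $\mathcal S$ be the convex set of symmetric positive definite $2\times2$ matrices of determinant at least one. Put
$$V(c)=\inf_M\ \E\,c\Big(\int_0^1M_t\,dB_t\Big),$$
where $M$ runs over bounded predictable processes with values in $\mathcal S$. A {\it test martingale} is an $\R^2$-valued martingale $P_t=p_0+\int_0^t\Gamma_s\,dB_s$ with $P_1\in L^{\theta}$ for some $\theta>1$. With $c^*$ the Legendre dual of $c$, put
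$$D(c,P)=2\,\E\int_0^1|\det\Gamma_t|^{1/2}\,dt-\E\,c^*(P_1).$$

\begin{theorem}\label{thm:limit}
Suppose $c:\R^2\to[0,\infty)$ is convex, has at most polynomial growth, and tends to infinity at infinity. Then, in both models, $T_N(c)$ converges in $L^1$ to
$$V(c)=\sup_P D(c,P),$$
where $P$ runs over the test martingales.
\end{theorem}

\begin{corollary}\label{cor:p}
For every $p\ge1$, we have $(N/\log N)^{p/2}\,\E C_p(N)\to(4\pi)^{-p/2}\,V(|\cdot|^p)$.
\end{corollary}

The corollary follows because two empirical measures of $N$ points have an optimal coupling given by a permutation. Since $\tr M^2\ge2\det M$, we have $V(|\cdot|^2)=2$, which recovers the constant of \cite{AST}.

\subsection{Variational principles}

The dual form of $T_N(c)$ resembles the principle of Gu, Luo, Sun and Yau \cite{GLSY} for transport with finite image; see also \cite{AHA}. Take $\sigma=1$ and attach a height $h_i$ to each $X_i$. The function
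\begin{equation}\label{eq:E}
E(h)=\int_\Omega\min_i\Big\{c\Big(\frac{y-X_i}{r}\Big)+h_i\Big\}\,dy-\frac1N\sum_ih_i
\end{equation}
is concave and its maximum is $T_N(c)$. For quadratic $c$ it is, up to normalization, the function of \cite{GLSY}. Its gradient lists the errors in the areas of the cells of a power diagram. Its Hessian is minus a weighted Laplacian on the graph of adjacent cells. A Newton step for $E$ therefore solves a Laplace equation whose right side is the error in mass.

The following picture illustrates the proofs but is not used in them. If the heights sample a function of slope $p$, the Hessian for a general cost resembles the operator $\dv(D^2c^*(p)\nabla\,\cdot\,)$. It depends on the slope, so a single linearization is not enough. We divide the scales between $1$ and $N^{-1/2}$ into ranges and take one Newton step for each range, with a Laplacian adapted to the outcome of the earlier steps. The logarithmic part of a planar Green function depends on the coefficients only through their determinant. So each step moves the displacement by a Gaussian vector whose covariance has a fixed determinant and a shape that we may choose. This is the problem $V(c)$. The slope of the heights becomes a test martingale, and the value of $E$ becomes $D(c,P)$. Formally, the Bellman equation of $V$ is the parabolic Monge--Amp\`ere equation $\partial_tu=(\det D^2u)^{1/2}$.

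Several ingredients are borrowed. Building a potential scale by scale goes back to \cite{AKT}, and passing between Poisson's equation and couplings is the method of \cite{CLPS,AST}. Scale-by-scale homogenization is used for another logarithmically divergent problem in \cite{CMOW}. The link between Monge--Amp\`ere operators and controlled diffusions is classical \cite{Kry}.

\subsection{The ultimate matching conjecture}

Now let the $Y_i$ be either independent uniform points or {\it evenly spread}. The latter means that $\Omega$ is partitioned into $N$ sets of area $1/N$ and diameter $O(N^{-1/2})$, the $i$-th of which contains $Y_i$. Given a permutation $\pi$ and $L>0$, measure the displacements in the two coordinates by
$$\Delta_{i,j}=\frac1L\Big(\frac N{\log N}\Big)^{1/2}\big|X_i^j-Y_{\pi(i)}^j\big|,\qquad j=1,2.$$
Talagrand poses the following problem in the chapter of \cite{Tal} on Shor's theorem.

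\medskip
\noindent{\bf Problem 2 (The ultimate matching conjecture)} {\it Is there a universal constant $L$ such that, whenever $1/\alpha_1+1/\alpha_2=1/2$, with high probability some $\pi$ satisfies
$$\sum_{i=1}^N\exp\big(\Delta_{i,j}^{\alpha_j}\big)\le2N,\qquad j=1,2\,?$$
For $(\alpha_1,\alpha_2)=(2,\infty)$ the second condition is read as $\max_i\Delta_{i,2}\le1$.}
\medskip

A positive answer would unify the theorems of \cite{AKT}, of Leighton and Shor \cite{LS}, and of Shor. Shor's theorem gives $\max_i\Delta_{i,2}\le1$ together with $\sum_i\Delta_{i,1}\le N$. Talagrand \cite{Tal94,Tal} strengthened the bound on the first coordinate to exponential integrability of any order $\alpha_1<1/2$, with $L$ depending on $\alpha_1$. We show that the answer to Problem 2 is no.

\begin{theorem}\label{thm:umc}
Let $4\le\alpha<\infty$ and $0<L\le\frac1{200}(\log\alpha)^{1/4}$. With probability tending to one, every permutation $\pi$ satisfies
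$$\frac1N\sum_{i=1}^N\Big(\exp\big(\Delta_{i,1}^2\big)+\exp\big(\Delta_{i,2}^\alpha\big)\Big)>10.$$
Consequently, the endpoint case $(2,\infty)$ of Problem 2 fails for every constant $L$. For finite $\alpha_2\ge4$, any valid constant exceeds $\frac1{200}(\log\alpha_2)^{1/4}$.
\end{theorem}

We do not decide whether the conjecture holds for a fixed finite pair, such as $(4,4)$, with $L$ depending on the pair. Theorem~\ref{thm:umc} rests on costs which are neither homogeneous nor isotropic, and it does not follow from Corollary~\ref{cor:p}.

Section 2 constructs the Newton steps. Sections 3 and 4 contain the proofs of Theorems~\ref{thm:limit} and~\ref{thm:umc}.

\section{Preliminaries on couplings, gradients and anisotropic Laplacians}

We write $d_p$ for the Wasserstein distance and $\|\cdot\|$ for the norm of $L^2(\R^2)$. Divergences are taken in the sense of distributions on $\R^2$. Constants $C$ do not depend on $N$.

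\subsection{Three standard facts}

First, the empirical measure $\mu_n$ of $n\ge2$ independent uniform points of $\Omega$ satisfies
\begin{equation}\label{eq:akt}
\E\,d_p(\mu_n,dx)^p\le C_p(\log n/n)^{p/2}
\end{equation}
for every $p\ge1$; see \cite{AKT,Led}.

Second, let $\rho,\rho'\ge1/2$ be probability densities on $\Omega$. Let $J$ be a bounded vector field vanishing outside $\Omega$ with $r\dv J=\rho-\rho'$, and put $\rho^t=(1-t)\rho+t\rho'$. Then there is a coupling $\gamma$ of $\rho$ and $\rho'$ such that
\begin{equation}\label{eq:flow}
\int\phi\Big(\frac{y-x}r\Big)d\gamma\le\int_0^1\!\!\int_\Omega\phi\Big(\frac J{\rho^t}\Big)\rho^t\,dx\,dt
\end{equation}
for all convex $\phi\ge0$. Indeed, $\rho^t$ solves the continuity equation with velocity $rJ/\rho^t$. By the superposition principle \cite[Theorem 8.2.1]{AGS} it is the law at time $t$ of a random integral curve. Take the law of the two endpoints and apply Jensen's inequality.

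Third, call a matrix process {\it elementary} if, for some $K$, its value on each interval $(k/K,(k+1)/K]$ is a finitely valued, almost everywhere continuous function of the normalized increments $\sqrt K(B_{(j+1)/K}-B_{j/K})$, $j<k$. A predictable process in $L^q(dt\otimes\mathbb P)$, $q<\infty$, with values in a closed convex set is a limit in that space of elementary processes with values in the same set.

\subsection{Truncation of gradients}

The next lemma is a scalar version of a theorem of M\"uller \cite{Mul}. We include its short proof.

\begin{lemma}\label{lem:trunc}
Let $\Lambda_0\subset\R^2$ be compact and convex, and let $\Lambda$ be its closed $\epsilon_0$-neighborhood, $\epsilon_0>0$. There is $C=C(\Lambda_0,\epsilon_0)$ with the following property. If $H\in C^1(\R^2)$ and $f=\dist(\nabla H,\Lambda_0)\in L^2$, then some Lipschitz function $\tilde H$ satisfies $\nabla\tilde H\in\Lambda$ almost everywhere and $\|\nabla\tilde H-\nabla H\|\le C\|f\|$.
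\end{lemma}

\begin{proof}
Let $s_0$ and $s_0+\epsilon_0|\cdot|$ be the support functions of $\Lambda_0$ and $\Lambda$. Let $A$ be the set where the Hardy--Littlewood maximal function of $f$ is at most $\lambda$. Its complement has area at most $C\|f\|^2/\lambda^2$.

Take $x,y\in A$, and let $z$ be uniform in the disc of radius $\theta|y-x|$ about their midpoint, where $\theta\le1/2$. Integrating $\nabla H$ along the segments $[x,z]$ and $[z,y]$ gives
$$H(y)-H(x)\le s_0(y-x)+C\theta|y-x|+\int_{[x,z]}f+\int_{[z,y]}f.$$
The point $x+t(z-x)$ is uniform in a disc of radius $t\theta|y-x|$ contained in the disc of radius $t|y-x|$ about $x$. So the first integral has mean at most $\theta^{-2}\lambda|y-x|$, and likewise the second. Choosing first $\theta$ and then $\lambda$ small, we get $H(y)-H(x)\le s_0(y-x)+\epsilon_0|y-x|$ on $A$. Hence
$$\tilde H(y)=\inf_{x\in A}\{H(x)+s_0(y-x)+\epsilon_0|y-x|\}$$
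agrees with $H$ on $A$ and has gradient in $\Lambda$. The two gradients agree almost everywhere on $A$, and they differ by at most $f+\operatorname{diam}\Lambda$ elsewhere.
\end{proof}

\subsection{The anisotropic Laplacian on a square}

Fix $S\in\mathcal S$ with $\det S=1$, and put
$$e(z)=\frac{S^{-1}z}{2\pi|S^{-1}z|^2},\qquad e(0)=0.$$
The fundamental solution of $\dv(S^2\nabla\,\cdot\,)$ is $\frac1{2\pi}\log|S^{-1}z|$. Its gradient is $S^{-1}e$ and its flux is $Se$. We need versions of these fields confined to a square.

Cut $\Omega$ into $m^2$ squares $q$ of side $\delta=1/m$ with centers $x_q$. Write $\avg_q$ for the average over these squares, and put $\eta=(\log m)^{-1/4}$.

\begin{lemma}\label{lem:kernel}
There are vector fields $u_q,g_q$ vanishing outside $\Omega$, with $g_q$ constant on each small square, and $C^1$ functions $f_q$ supported in the interior of $\Omega$, such that the following hold as $m\to\infty$. The constants depend only on $S$.

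(a) $\dv u_q=m^21_q-1_\Omega$, and $\avg_qu_q$, $\avg_qg_q$, $\avg_qf_q$ vanish identically.

(b) The function $\Phi_q=|u_q|+|g_q|+|\nabla f_q|$ satisfies $\Phi_q\le Cm$ and $\avg_q\Phi_q^2\le C\log m$ at every point.

(c) $\avg_q\big(\|u_q-Sg_q\|^2+\|\nabla f_q-S^{-1}g_q\|^2\big)=o(\log m)$.

(d) $\avg_q\,g_qg_q^T=\frac{\log m}{4\pi}(I+o(1))$, uniformly at points of $\Omega$ at distance at least $\eta$ from $\partial\Omega$.
\end{lemma}

\begin{proof}
We first ignore the vanishing of the averages. Write $z=x-x_q$ and $d=\dist(x_q,\partial\Omega)\ge\delta/2$. Let $g_q(x)=e(\hat x-x_q)$, where $\hat x$ is the center of the small square containing $x$.

The field
$$v_t=\frac{z}{2\pi\max(|S^{-1}z|,t)^2}$$
has as its divergence the uniform probability density $\omega_t$ on the ellipse $|S^{-1}z|\le t$. Outside that ellipse it equals $Se(z)$. Let $1/\kappa$ be twice the largest eigenvalue of $S$. Then $\omega_{\kappa\delta}$ is supported in $q$, while $\omega_{2\kappa d}$ and $v_{\kappa\delta}-v_{2\kappa d}$ are supported in the square of side $2d$ centered at $x_q$.

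A function $\phi$ of mean zero on a square of side $\ell$ is the divergence of a field supported in that square and bounded by $C\ell\sup|\phi|$. To see this, integrate $\phi$ minus its row averages horizontally, and integrate the row averages vertically. Hence $m^21_q-\omega_{\kappa\delta}$ is the divergence of a field of size $O(1/\delta)$ supported in $q$. Next, pass from $\omega_{2\kappa d}$ to $1_\Omega$ through the uniform densities on nested squares in $\Omega$ of sides $\min(2^jd,1)$, $j\ge1$. This exhibits $\omega_{2\kappa d}-1_\Omega$ as the divergence of a field of size $O(1/(|z|+d))$ supported in $\Omega$. Let $u_q$ be the sum of these two fields and $v_{\kappa\delta}-v_{2\kappa d}$. It has the required divergence, and on $\Omega$
$$|u_q|+|g_q|\le\frac C{|z|+\delta},\qquad|u_q-Sg_q|\le\frac{C\delta}{(|z|+\delta)^2}+\frac C{|z|+d}.$$
Thus $\|u_q-Sg_q\|^2\le C\log(2/d)$, which has bounded average over $q$.

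Take a smooth $\chi$ with values in $[0,1]$, supported in the interior of $\Omega$, equal to one at distance at least $\eta$ from $\partial\Omega$, and with $|\nabla\chi|\le C/\eta$. Put $f_q=\frac{\chi}{4\pi}\log(|S^{-1}z|^2+\delta^2)$. On $\Omega$,
$$|\nabla f_q-S^{-1}g_q|\le\frac{C\delta}{(|z|+\delta)^2}+\frac{C(1-\chi)}{|z|+\delta}+\frac C\eta\big(1+|\log(|z|+\delta)|\big).$$
So $\avg_q\|\nabla f_q-S^{-1}g_q\|^2\le C(\eta\log m+\eta^{-2})=o(\log m)$. These estimates give (b) and (c).

Since $\det S=1$, the substitution $z\mapsto Sz$ shows that
$$\int_{\delta<|S^{-1}z|<1}e\,e^T\,dz=\frac{\log m}{4\pi}\,I.$$
The average in (d) is a Riemann sum which differs from this integral by $O(1+\log(1/\eta))$.

Finally, subtract from $u_q,g_q,f_q$ their averages over $q$. This preserves the divergence of $u_q$, as well as (b) and (c). It preserves (d) because $\avg_qg_q=O(1)$.
\end{proof}

\subsection{One Newton step for each range of scales}

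Fix $K\ge1$ and let $m=\lfloor(N/\log^4N)^{1/2K}\rfloor$. For $0\le k\le K$, the squares of {\it level} $k$ are those of the grid of side $m^{-k}$ in $\Omega$. Writing $a=m^{-K}$, we have
$$a\sim N^{-1/2}\log^2N,\qquad\log m\sim\frac{\log N}{2K}.$$
Let $\rho_k,\rho_k'$ be the densities obtained by averaging $\mu,\mu'$ over the squares of level $k$. Put $\nu=\mu-\mu'$ and $\nu_k=\rho_k-\rho_k'$, so that $\nu_0=0$. Let $\mathcal F_k$ record which square of level $k$ contains each sample point.

Let $\mathcal G_k\in\mathcal F_k$ be the event that $\rho_k$ and $\rho'_k$ are everywhere within $1/\log N$ of one. By Chernoff's bound, its complement has probability smaller than any power of $1/N$. All quantities below are bounded by powers of $N$, so these complements contribute nothing to our limits. Applying \eqref{eq:akt} in each square of level $K$, given $\mathcal F_K$, we get for every $p\ge1$
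\begin{equation}\label{eq:fine}
\E\,d_p(\mu,\rho_K)^p+\E\,d_p(\mu',\rho_K')^p\le C\Big(\frac{\log\log N}N\Big)^{p/2}=o(r^p).
\end{equation}

From now on, a random field is viewed as a random variable by evaluating it at an independent uniform point of $\Omega$. Both halves of Theorem~\ref{thm:limit} rest on the following proposition.

\begin{proposition}\label{prop:key}
For $0\le k<K$, let $S_k$ be a measurable function on $(\R^2)^k$ taking finitely many values in $\mathcal S$, all of determinant one. There are random bounded vector fields $U_k,G_k$ and random $C^1$ functions $F_k$, all vanishing outside $\Omega$, with the following properties. Here $S_k$ stands for $S_k(G_0,\dots,G_{k-1})$.

(a) $G_k$ is constant on the squares of level $k+1$, $F_k$ vanishes near the boundaries of the squares of level $k$, and $r\dv U_k=\nu_{k+1}-\nu_k$.

(b) For every $p<\infty$, $G_k$ is bounded in $L^p$, and in $L^p$
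$$U_k-K^{-1/2}S_kG_k\to0,\qquad\nabla F_k-K^{-1/2}S_k^{-1}G_k\to0.$$

(c) $(G_0,\dots,G_{K-1})$ converges in law to $K$ independent standard Gaussian vectors.
\end{proposition}

\begin{proof}
Suppose $G_0,\dots,G_{k-1}$ have been constructed and are $\mathcal F_k$-measurable. Let $Q=x_0+\ell\Omega$ be a square of level $k$. The matrix $S_k$ is constant on $Q$, and we apply Lemma~\ref{lem:kernel} to it. For $x=x_0+\ell y\in Q$, put $\nu_q=\nu(x_0+\ell q)$ and
$$U_k(x)=\frac1{r\ell}\sum_q\nu_qu_q(y),\qquad F_k(x)=\frac1r\sum_q\nu_qf_q(y),\qquad G_k(x)=\frac{\sqrt K}{r\ell}\sum_q\nu_qg_q(y).$$
These are $\mathcal F_{k+1}$-measurable, and (a) follows from Lemma~\ref{lem:kernel}(a).

Condition on $\mathcal F_k$ and assume $\mathcal G_k$. There are $n\sim\sigma N\ell^2$ sample points in $Q$, and they are independent and uniform in $Q$. The kernels have average zero over $q$, so Lebesgue measure contributes nothing when $\sigma=1$. Therefore each of $U_k(x)$, $\nabla F_k(x)$ and $K^{-1/2}G_k(x)$ is a sum of $n$ independent centered terms. Each term is $\pm(rN\ell)^{-1}$ times the corresponding kernel at a uniformly random $q$. Moreover
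$$\frac n{(rN\ell)^2}\sim\frac{4\pi}{K\log m},\qquad\frac m{rN\ell}\le\frac1{rNa}\to0.$$
By Lemma~\ref{lem:kernel}(b), the sums have bounded variance and uniformly small terms. Rosenthal's inequality then bounds all their moments. Lemma~\ref{lem:kernel}(c) gives the convergence in (b) for $p=2$, and interpolation gives it for all $p$.

Suppose $y$ is at distance at least $\eta$ from $\partial\Omega$, which has probability $1-O(\eta)$. By Lemma~\ref{lem:kernel}(d) and Lindeberg's theorem, the law of $G_k(x)$ given $\mathcal F_k$ and $x$ tends to the standard Gaussian law. The convergence is uniform, since only finitely many matrices occur. As $G_0(x),\dots,G_{k-1}(x)$ are determined by $\mathcal F_k$ and $x$, part (c) follows by induction.
\end{proof}

We use the proposition in the following way. Given an elementary process, we define $S_k$ and an orthogonal matrix $O_k$ recursively from its $k$-th value, evaluated at $O_0G_0,\dots,O_{k-1}G_{k-1}$ in place of the Brownian increments. If the $G_k$ are independent standard Gaussian vectors, then so are the $O_kG_k$. By induction, all the matrices involved are almost everywhere continuous functions of $(G_0,\dots,G_{K-1})$. So (b) and (c) allow us to pass to the limit in expectations of continuous functions of polynomial growth.

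\section{A proof of Theorem~\ref{thm:limit}}

There are three steps. We first turn a process $M$ into a coupling, which bounds the cost from above. We then turn a test martingale into heights, which bounds it from below. Last, we show that the two bounds meet. Fix $q\ge2$ with $c(z)\le C(1+|z|^q)$.

\subsection{The upper bound}

We show that $\limsup\E T_N(c)\le V(c)$. By convexity,
\begin{equation}\label{eq:lip}
|c(z+z')-c(z)|\le C(1+|z|+|z'|)^{q-1}|z'|.
\end{equation}
By this and the Burkholder--Davis--Gundy inequality, it suffices to prove $\limsup\E T_N(c)\le\E\,c(Z)$ for $Z=\int_0^1M\,dB$ with $M$ elementary and $\mathcal S$-valued.

Write the $k$-th value of $M$ as $M_k=(1+t_k^2)^{1/2}S_k$, with $t_k\ge0$ and $\det S_k=1$. Let $R$ be the rotation by a right angle, and let $O_k$ be the rotation $(1+t_k^2)^{-1/2}(I+t_kR)$. Apply Proposition~\ref{prop:key} and put
$$J=\sum_{k<K}\big(U_k+R\nabla(t_kF_k)\big).$$
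Here $t_k$ is constant on the squares of level $k$, so $t_kF_k$ is $C^1$. Rotated gradients have no divergence, so $r\dv J=\rho_K-\rho_K'$. Since $RS_k^{-1}=S_kR$, the field $J$ differs from
$$K^{-1/2}\sum_kS_k(I+t_kR)G_k=K^{-1/2}\sum_kM_kO_kG_k$$
by a term tending to zero in every $L^p$. Thus $J$ converges in law to $Z$, with all moments bounded.

On $\mathcal G_K$ we apply \eqref{eq:flow}, in which $\rho^t=1+O(1/\log N)$. It gives a coupling of $\rho_K$ and $\rho_K'$ with expected cost at most $\E\,c(Z)+o(1)$, under which $(y-x)/r$ has bounded $q$-th moment. Glue it to the $d_q$-optimal couplings of $\mu$ with $\rho_K$ and of $\rho_K'$ with $\mu'$. By \eqref{eq:fine}, \eqref{eq:lip} and H\"older's inequality, the expected cost changes by $o(1)$.

\subsection{The lower bound}

No growth condition is needed here, which matters in \S4.

\begin{proposition}\label{prop:lower}
Let $c:\R^2\to[0,\infty)$ be convex and tend to infinity at infinity. Let $P$ be a test martingale and $b_0<D(c,P)$. Then there is a Lipschitz function $c_1\le c$ such that $T_N(c_1)>b_0$ with probability t ending to one.
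\end{proposition}

\begin{proof}
{\it Reduction to a bounded martingale.} The function $c^*$ is bounded below, and it is finite near $0$. Stop $P$ when it leaves a large disc, and multiply it by a number slightly less than one. By Jensen's inequality and monotone convergence, we keep $D(c,P)>b_0$. So we may assume that $P$ takes values in a compact convex set $\Lambda_0\ni0$ lying in the interior of $\{c^*<\infty\}$. Choose $\epsilon_0$ so that the closed $\epsilon_0$-neighborhood $\Lambda$ of $\Lambda_0$ also lies in that interior. Let $\psi$ be a bounded Lipschitz function on $\R^2$ which equals $c^*$ on $\Lambda$, and put
$$c_1(z)=\max_{p\in\Lambda}\{p\cdot z-\psi(p)\}.$$
Then $c_1\le c$, the function $c_1$ is Lipschitz, and $c_1(z)\ge\epsilon_0|z|-C$.

\smallskip
{\it The heights.} Fix $\epsilon>0$. Choose an elementary process $\Gamma'$ with invertible values and $\E\int_0^1|\Gamma'-\Gamma|^2dt\le\epsilon^2$. Let $P'=p_0+\int_0^1\Gamma'\,dB$. In the rest of the proof, constants $C$ do not depend on $\epsilon$ or $\Gamma'$, while terms $o(1)$ may.

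By polar decomposition, the $k$-th value of $\Gamma'$ is $\Gamma_k'=\beta_kS_k^{-1}O_k^{-1}$, where $\beta_k=|\det\Gamma_k'|^{1/2}$, $S_k\in\mathcal S$ has determinant one, and $O_k$ is orthogonal. Apply Proposition~\ref{prop:key} and put
$$H(x)=p_0\cdot x+\sum_k\beta_kF_k(x),\qquad J=\sum_kU_k.$$
Up to terms tending to zero in every $L^p$, we have on $\Omega$
$$\nabla H=p_0+K^{-1/2}\sum_k\beta_kS_k^{-1}G_k=p_0+K^{-1/2}\sum_k\Gamma_k'O_kG_k,\qquad J=K^{-1/2}\sum_kS_kG_k.$$
Outside $\Omega$ we have $\nabla H=p_0\in\Lambda_0$. It follows that
\begin{equation}\label{eq:gain}
\E\int_\Omega\nabla H\cdot J\to2\,\E\int_0^1|\det\Gamma_t'|^{1/2}dt,\qquad\E\int_\Omega\psi(\nabla H)\to\E\,\psi(P'),
\end{equation}
and that $\E\|\dist(\nabla H,\Lambda_0)\|^2\le\epsilon^2+o(1)$.

Let $\tilde H$ be given by Lemma~\ref{lem:trunc}. Let $\hat H$ be its convolution with a standard mollifier of radius $s=N^{-1/2}\log N$, and note that $r\ll s\ll a$. Then $\nabla\hat H\in\Lambda$ and $|D^2\hat H|\le C/s$ everywhere. Up to an error tending to zero in $L^2$, the field $\nabla H$ is constant on squares of side $a$. So mollifying $\nabla H$ changes it by $o(1)$ in $L^2$, and
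\begin{equation}\label{eq:close}
\E\|\nabla\hat H-\nabla H\|^2\le C\epsilon^2+o(1).
\end{equation}

\smallskip
{\it The value of the heights.} We now estimate the function \eqref{eq:E} at $h_i=\hat H(X_i)/r$, in a form which covers both models. Integrate the inequality $p\cdot z\le c_1(z)+\psi(p)$, valid for $p\in\Lambda$, along the segment from $x$ to $y$. This gives
$$\frac{\hat H(y)-\hat H(x)}r\le c_1\Big(\frac{y-x}r\Big)+\psi(\nabla\hat H(x))+\frac Cs|y-x|.$$
Let $\gamma$ be an optimal coupling for $c_1$. The two bounds on $c_1$ give $\int|y-x|\,d\gamma\le C(r+d_1(\mu,\mu'))$. Also $\psi(\nabla\hat H)$ is $C/s$-Lipschitz. Hence
$$T_N(c_1)\ge-\frac1r\int\hat H\,d\nu-\int_\Omega\psi(\nabla\hat H)\,dx-\frac Cs\big(r+d_1(\mu,\mu')+d_1(\mu,dx)\big).$$
The last term has expectation $O(r/s)=o(1)$ by \eqref{eq:akt}. Since $\hat H$ is $C$-Lipschitz, \eqref{eq:fine} lets us replace $\nu$ by $\nu_K$ at an expected cost of $o(1)$.

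Let $J^0$ be the field $\sum_kU_k$ obtained from Proposition~\ref{prop:key} when every $S_k$ is the identity. Then $r\dv J^0=r\dv J=\nu_K$ and $\E\|J^0\|^2\to2$. Therefore
$$-\frac1r\int\hat H\,\nu_K\,dx=\int\nabla H\cdot J+\int(\nabla\hat H-\nabla H)\cdot J^0.$$
Combining this with \eqref{eq:gain} and \eqref{eq:close}, we obtain
$$\liminf_{N\to\infty}\E T_N(c_1)\ge2\,\E\int_0^1|\det\Gamma_t'|^{1/2}dt-\E\,\psi(P')-C\epsilon.$$
As $\epsilon\to0$, the right side tends to $D(c,P)>b_0$.

\smallskip
{\it Concentration.} Moving one sample point changes $T_N(c_1)$ by at most $C/(Nr)$. By the Efron--Stein inequality, the variance of $T_N(c_1)$ is at most $C/(Nr^2)=O(1/\log N)$. This proves the proposition.
\end{proof}

\subsection{The two bounds coincide}

\begin{lemma}\label{lem:dual}
Under the hypotheses of Theorem~\ref{thm:limit}, some test martingale $P$ has $D(c,P)\ge V(c)$.
\end{lemma}

\begin{proof}
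The map $Z\mapsto\E\,c(Z)$ is convex and continuous on $L^q$ of Wiener space, and its dual is $P_1\mapsto\E\,c^*(P_1)$. The integrals $\int_0^1M\,dB$ in the definition of $V$ form a convex subset of $L^q$. By Fenchel's duality theorem there is $P_1\in L^{q/(q-1)}$ with
$$V(c)=\inf_M\E\Big[P_1\cdot\int_0^1M\,dB\Big]-\E\,c^*(P_1).$$
By martingale representation, $P_1=p_0+\int_0^1\Gamma\,dB$. The first expectation is then $\E\int_0^1\tr(\Gamma_t^TM_t)\,dt$.

Let $\Gamma^s$ be the symmetric part of a matrix $\Gamma$. If $\Gamma^s$ is not positive semi-definite, then $\inf_{M\in\mathcal S}\tr(\Gamma^TM)=-\infty$. Otherwise this infimum is $2(\det\Gamma^s)^{1/2}$, and $\det\Gamma^s\le\det\Gamma$. In both cases it is at most $2|\det\Gamma|^{1/2}$. Choose $M_t$ to be a measurable minimizer over $\{M\in\mathcal S:|M|\le n\}$ and let $n\to\infty$. Monotone convergence gives $V(c)\le D(c,P)$.
\end{proof}

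By \S3.1, Proposition~\ref{prop:lower} and Lemma~\ref{lem:dual},
$$\limsup\E T_N(c)\le V(c)\le\sup_PD(c,P)\le\liminf\E T_N(c),$$
so all four numbers are equal. Proposition~\ref{prop:lower} also shows that, for each $\epsilon>0$, $T_N(c)>V(c)-\epsilon$ with probability tending to one. Since $T_N(c)\ge0$ and its mean tends to $V(c)$, the convergence holds in $L^1$. This proves Theorem~\ref{thm:limit}.

\section{A proof of Theorem~\ref{thm:umc}}

By Proposition~\ref{prop:lower}, it is enough to find one good test martingale. Write $\ell(u)=\log(e+|u|)$. Given $\alpha\ge4$, define $b\in(0,1]$ by $1/b=\log_2\alpha-1$.

\begin{lemma}\label{lem:example}
There is a test martingale $P$, with terminal value $P_1=(p_1,p_2)$, such that
$$\E\int_0^1|\det\Gamma_t|^{1/2}dt=b^{-1/4},\qquad\E\,|p_1|\,\ell(p_1)^{1/2}\le10,\qquad\E\,|p_2|\,\ell(p_2)^{1/\alpha}\le e.$$
\end{lemma}

\begin{proof}
Put $\epsilon=2^{-1/b}=2/\alpha$ and $v(x)=(x^2+\epsilon^2)^{1/2}$. Let $B=(B^1,B^2)$, and let $\xi$ solve
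$$d\xi_t=\Big(\frac{v_t}b\Big)^{1/2}dB^1_t+\frac{\xi_t}{2v_t}\,dt,\qquad\xi_0=0,\qquad v_t=v(\xi_t).$$
The coefficients are Lipschitz, so $\xi$ is well defined and has all moments.

We first bound $\xi$ independently of $b$. Define an even function $f\ge0$ by
$$f(0)=0,\qquad f'(x)=b\,v(x)^{-b}\int_0^xv(u)^{b-1}du.$$
Differentiation gives $\frac v{2b}f''+\frac x{2v}f'=\frac12$. By It\^o's formula and Fatou's lemma, $\E f(\xi_t)\le t/2$. For $x\ge0$ we have $v(x)\le x+\epsilon$, and hence $f'(x)\ge1-(\epsilon/(x+\epsilon))^b$. This is at least $1-\epsilon^b=1/2$ when $x\ge1$. Thus $|x|\le1+2f(x)$, and for $t\le1$
\begin{equation}\label{eq:xi}
\E|\xi_t|\le2,\qquad\E\,\xi_t^2=\int_0^t\E\Big(\frac{v_s}b+\frac{\xi_s^2}{v_s}\Big)ds\le\frac6b.
\end{equation}

Now define
$$A_t=\frac1b\exp\int_0^t\frac{ds}{v_s},\qquad\lambda_t=\frac{\xi_t}{\sqrt{A_t}},\qquad\mathcal E_t=\exp\Big(\int_0^t\Big(\frac{A_s}{v_s}\Big)^{1/2}dB_s^2-\frac{A_t-A_0}2\Big).$$
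We have $1/b\le A_t\le e^{1/\epsilon}/b$ and $dA_t=(A_t/v_t)\,dt$. The growth of $A$ cancels the drift of $\xi$, so that
$$d\lambda_t=\Big(\frac{v_t}{bA_t}\Big)^{1/2}dB^1_t,\qquad d\mathcal E_t=\mathcal E_t\Big(\frac{A_t}{v_t}\Big)^{1/2}dB_t^2.$$
These are orthogonal martingales with all moments finite. Hence $P_t=(\lambda_t\mathcal E_t,\ \mathcal E_t)$ is a test martingale, with
$$\Gamma_t=\mathcal E_t\begin{pmatrix}(v_t/bA_t)^{1/2}&\lambda_t(A_t/v_t)^{1/2}\\0&(A_t/v_t)^{1/2}\end{pmatrix}.$$
So $|\det\Gamma_t|^{1/2}=b^{-1/4}\mathcal E_t$, which gives the first claim.

Condition on $B^1$, which determines $\xi$, $A$ and $\lambda$, and let $\Sigma=A_1-A_0$. Then $\mathcal E_1$ has mean one. Under the probability with density $\mathcal E_1$, the variable $\log\mathcal E_1$ is Gaussian with mean $\Sigma/2$ and variance $\Sigma$. Therefore
\begin{equation}\label{eq:ent}
\E\big[\mathcal E_1\log_+\mathcal E_1\mid B^1\big]\le\Sigma/2+\sqrt\Sigma\le\Sigma+1/2\le A_1.
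\end{equation}
We have $\ell(\lambda_1\mathcal E_1)\le\ell(\lambda_1)+\log_+\mathcal E_1$ and $\ell(u)^{1/2}\le1+|u|$. By Jensen's inequality, \eqref{eq:ent} and \eqref{eq:xi},
$$\E\,|p_1|\,\ell(p_1)^{1/2}\le\E\,|\lambda_1|\big(1+|\lambda_1|+\sqrt{A_1}\big)\le2\,\E|\xi_1|+b\,\E\,\xi_1^2\le10.$$
Finally, $1/b\le1/\epsilon$ and $1/\epsilon\ge2$. So \eqref{eq:ent} gives
$$\E\,\mathcal E_1\ell(\mathcal E_1)\le2+e^{1/\epsilon}/\epsilon\le e^{2/\epsilon}=e^\alpha.$$
Jensen's inequality for the probability with density $\mathcal E_1$ yields the third claim.
\end{proof}

We can now finish the proof. Take $\sigma=2$ if the $Y_i$ are random and $\sigma=1$ if they are evenly spread. Put $L'=L\sqrt{8\pi/\sigma}\le6L$ and
$$c(z)=\exp\big((z_1/L')^2\big)+\exp\big(|z_2/L'|^\alpha\big).$$
The average in Theorem~\ref{thm:umc} is $\frac1N\sum_ic((Y_{\pi(i)}-X_i)/r)$.

For $u,z\ge0$ and $\beta\ge2$ we have
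$$uz\le\exp(z^\beta)+2u\,\ell(u)^{1/\beta}.$$
This is clear if $z\le2\ell(u)^{1/\beta}$. Otherwise both $u$ and $z$ are at most $\exp(z^\beta/2)$. It follows that
$$c^*(p/L')\le2|p_1|\,\ell(p_1)^{1/2}+2|p_2|\,\ell(p_2)^{1/\alpha}.$$
Since $1/b\ge\frac12\log\alpha$ and $L'\le\frac3{100}(\log\alpha)^{1/4}$, the martingale of Lemma~\ref{lem:example} satisfies
$$D(c,P/L')\ge\frac{2b^{-1/4}}{L'}-2(10+e)>11.$$
By Proposition~\ref{prop:lower} there is a Lipschitz $c_1\le c$ with $T_N(c_1)>11$ with probability tending to one.

For random $Y_i$, every permutation is a coupling of $\mu$ and $\mu'$, and the first assertion follows. For evenly spread $Y_i$, spread the mass of each $Y_i$ uniformly over the set containing it. This turns a permutation into a coupling of $\mu$ with Lebesgue measure, and changes its $c_1$-cost by $O(N^{-1/2}/r)=o(1)$. The first assertion follows again.

It remains to deduce the statements about Problem 2. Suppose $\pi$ satisfies the conditions there. Since $\alpha_1\ge2$, we have $\exp(u^2)\le e+\exp(u^{\alpha_1})$ for $u\ge0$. So the average of $\exp(\Delta_{i,1}^2)$ is at most $e+2$. The average of $\exp(\Delta_{i,2}^\alpha)$ is at most $2$ if $\alpha=\alpha_2<\infty$, and it is at most $e$ for every $\alpha$ if $\alpha_2=\infty$. In either case the total is less than $10$. For finite $\alpha_2\ge4$ this forces $L>\frac1{200}(\log\alpha_2)^{1/4}$. For $\alpha_2=\infty$ we may take $\alpha$ arbitrarily large, so no $L$ works.

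\end{document}
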